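\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\setlist[enumerate]{label=(\roman*)}

\title{Morse--Smale directions on homothety surfaces\\ of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact homothety (or dilation) surface whose singularities are Euclidean cone points. We prove that, unless $X$ is a translation surface, its Morse--Smale directions form an open set of full measure. There is no condition on the genus or on the holonomy. In particular $X$ has an attracting closed trajectory, as conjectured by Duryev, Fougeron, and Ghazouani. The main step is a rigidity theorem: a probability measure on the moduli space of such surfaces that is invariant under the triangular group is carried by translation surfaces.
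\end{abstract}

\maketitle

On a translation surface, the linear flow is uniquely ergodic in almost every direction \cite{KMS}. If the sides of a polygon may be glued by homotheties as well as translations, the opposite behavior is expected. In almost every direction, every trajectory should leave a repelling cycle and approach an attracting one. Bowman and Sanderson \cite{BS} proved this for a family of genus $2$ surfaces by computing the intervals of such directions and adding up their lengths. The expectation is that it holds on every homothety surface that is not a translation surface, although even the existence of one attracting cycle has been an open problem.

In this article we prove the statement for all homothety surfaces with Euclidean cone points. A set of exceptional directions of positive measure would give an invariant probability measure on moduli space. We rule out such a measure by studying the Zariski closure of a typical orbit.

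Section~\ref{S:def} contains the definitions, the main results, and the facts about trajectories that we quote. The measure is constructed in \S\ref{S:rec}. Its analytic properties are established in \S\ref{S:an} and its algebraic properties in \S\ref{S:alg}. In \S\ref{S:end} we reach a contradiction and deduce the main results.

\section{Definitions and results}\label{S:def}

\subsection{Homothety surfaces}

\begin{defn}
A \emph{homothety surface} is a closed connected oriented surface $X$ with a finite set $\Sigma=\{p_1,\dots,p_r\}$ and an atlas on $X\setminus\Sigma$ whose transition maps have the form $z\mapsto az+b$ with $a>0$. As in \cite{BFG}, each $p_i$ is required to have a neighborhood isomorphic to a Euclidean cone, of angle $2\pi(k_i+1)$ with $k_i\ge0$.
\end{defn}

In the coordinates of the atlas, $dx$ and $dy$ are closed forms with values in a flat line bundle $L$ on $X$. On the universal cover, a deck transformation $\gamma$ multiplies them by $e^{\omega(\gamma)}$, where $\omega\in H^1(X;\R)$ is the \emph{holonomy class}. The surface is a translation surface exactly when $\omega=0$.

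\subsection{Trajectories, cycles, and cylinders}

A \emph{trajectory} is a curve of constant slope in $X\setminus\Sigma$. It is a \emph{separatrix} if it issues from $\Sigma$, a \emph{saddle connection} if both of its ends lie in $\Sigma$, and a \emph{cycle} if it is closed. A cycle with trivial holonomy lies in a \emph{Euclidean cylinder} of parallel cycles. Any other cycle is called \emph{hyperbolic}. It attracts in one direction, and it lies in an \emph{affine cylinder}, the quotient of a sector by a homothety, whose cycles have slopes filling an open interval. Cylinders are taken to be maximal. We regard a cycle as spiraling to itself.

\begin{defn}
A slope $m$ is \emph{Morse--Smale} if there is no saddle connection of slope $m$, there are finitely many cycles of slope $m$, all hyperbolic, and every half-trajectory of slope $m$ that does not end in $\Sigma$ spirals to one of them.
\end{defn}

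\subsection{Affine deformations}

For $\tau=m+ie^{-t}$ in the upper half-plane $\HH$, let $X_\tau$ be the surface with charts $(e^{-t}x,\ y-mx)$. A complex coordinate on it is
\[
z_\tau=y-\tau x,
\]
so the $X_\tau$ form a holomorphic family of Riemann surfaces, which we call the \emph{disc} of $X$.

A surface is \emph{triangulable} if it has a triangulation by saddle connections. Every surface becomes triangulable once enough regular points are added to $\Sigma$. Let $\cM$ be the moduli space of triangulable surfaces with given genus and labeled cone angles, equipped with a level $3$ structure. The surfaces that have a triangulation with all angles at least $1/k$ form a compact set $\cK_k\subset\cM$. The maps $X\mapsto X_\tau$ define an action on $\cM$ of the group $P$ of orientation-preserving affine maps of the line. The subgroup $m=0$ is the \emph{Teichm\"uller flow}, and the subgroup $t=0$ is the \emph{horocycle flow}.

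\subsection{Main results}

\begin{thm}\label{T:main1}
If a homothety surface is not a translation surface, then its Morse--Smale directions form an open set of full Lebesgue measure.
\end{thm}

\begin{thm}\label{T:main2}
Every $P$-invariant probability measure on $\cM$ is carried by translation surfaces.
\end{thm}

\begin{cor}\label{C:main}
Let $X$ be a homothety surface that is not a translation surface.
\begin{enumerate}
\item $X$ contains an affine cylinder, and the slopes of its hyperbolic cycles are dense.
\item If $X$ is triangulable, its Veech group is not a lattice.
\end{enumerate}
\end{cor}

\subsection{Remarks on results}

The statement of Theorem~\ref{T:main1} was asked for by Ghazouani \cite[Question 3]{Gh} and is recorded as his conjecture in \cite[Conjecture 2.3]{HW}. It implies the three conjectures listed in \cite[\S1]{Ta}. The weakest of these, the existence of a hyperbolic cycle, comes from \cite{DFG} and is posed again in \cite{BGT}. The papers \cite{Gh,Ta,BGT} also allow singular points with nontrivial local holonomy. We do not treat those surfaces, and we obtain no bound on the Hausdorff dimension of the exceptional directions.

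Liousse \cite{Li} showed that Morse--Smale dynamics is topologically generic among transversely affine foliations. Full measure results have been obtained for particular surfaces and for surfaces of low complexity \cite{BS,BFG,Gh,HW}. For general surfaces, Tahar \cite{Ta} proved that Morse--Smale directions are dense when there is a horizon saddle connection. Boulanger, Ghazouani, and Tahar \cite{BGT} proved that slopes of cycles are always dense, without deciding whether any of the cycles is hyperbolic.

Several ideas are borrowed. The description of degenerating Delaunay triangles in \S\ref{S:rec} follows \cite{BGT}. Lemma~\ref{L:eta} says that $\omega$ lies in what is called the Forni subspace for translation surfaces \cite{Fo}. The norm in \S\ref{SS:exp} is a variant of the one in \cite{AGY}. Lemma~\ref{L:Lie} is the argument used for the Ax--Schanuel theorem in \cite{BCFN}. The use of an extreme Lyapunov exponent to produce a transvection is in the spirit of \cite{EFW}. The multiplication of tangent vectors in \S\ref{S:end} resembles the one on Dubrovin's Frobenius manifolds of Hurwitz type.

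\subsection{Pencils and Delaunay triangulations}

The facts in this subsection hold for any surface glued from triangles by homotheties. Such a surface may have local holonomy at its vertices, and it may have boundary unless we say that it is closed. A \emph{pencil} is the family of trajectories that leave one point in an open interval of directions.

\begin{enumerate}[label=(F\arabic*)]
\item (Veech; see \cite{DFG,BGT}.) On a closed triangulable surface every affine cylinder has angle less than $\pi$, and every maximal immersed disc has a point of $\Sigma$ on its boundary. There is a \emph{Delaunay triangulation}, in which the open circumdisc of each triangle immerses in $X\setminus\Sigma$.
\item (\cite[Lemma 3.3]{Ta}.) On a closed surface without affine cylinders, every pencil contains a trajectory that hits $\Sigma$.
\item (\cite[Corollary 4.6]{Ta}; see also \cite[\S2]{BGT}.) On a connected surface with nonempty boundary, every pencil has a subpencil whose trajectories all cross the boundary or all spiral to hyperbolic cycles.
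\item (Poincar\'e--Bendixson and Maier; see \cite{NZ}.) In a direction without saddle connections, an infinite half-trajectory either spirals to a hyperbolic cycle or accumulates on a non-closed recurrent trajectory. These recurrent trajectories have only finitely many distinct closures.
\end{enumerate}

There are finitely many hyperbolic cycles of each slope \cite[Lemma 3.2]{Ta}.

\begin{lemma}\label{L:sep}
If every separatrix of slope $m$ crosses the boundary or spirals to a hyperbolic cycle, then so does every half-trajectory of slope $m$ that avoids $\Sigma$. On a connected surface with boundary this holds for an open dense set of slopes.
\end{lemma}

\begin{proof}
By (F4) it is enough to exclude a non-closed recurrent trajectory. No separatrix can accumulate on such a trajectory. It therefore crosses some edge within a maximal open interval that meets no separatrix. When it returns to that interval, the interval is mapped affinely onto itself, so the trajectory is closed. The last statement follows by applying (F3) to each separatrix in turn.
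\end{proof}

On a closed surface with $\Sigma\ne\emptyset$, then, a slope is Morse--Smale exactly when all of its separatrices spiral to hyperbolic cycles. This is an open condition.

\section{Recurrence}\label{S:rec}

The goal of this section is the following.

\begin{thm}\label{T:rec}
Suppose that $\omega\neq0$ and that the slopes that are not Morse--Smale on $X$ have positive measure. Then, after points are added to $\Sigma$, there is a $P$-invariant probability measure on $\cM$ that gives no mass to translation surfaces.
\end{thm}

Choose a bounded interval $I$ in which these slopes have positive measure. Add so many points to $\Sigma$ that $X$ is triangulable, and that no infinite sector between a vertical ray and a ray with slope near $I$ immerses in $X\setminus\Sigma$. There are countably many cylinders, and each slope occurs in finitely many. So there is a set $B\subset I$ of positive measure, containing no Morse--Smale slope, such that
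\begin{equation}\label{E:B}
\text{the slope interval of each affine cylinder contains $B$ or is disjoint from $B$.}
\end{equation}

\subsection{Quadrants}

Fix a cone chart at each $p\in\Sigma$. It gives a unit of length at $p$ on every $X_\tau$. A point of the infinite cone at $p$ is \emph{free} if the segment from the apex to that point develops a trajectory from $p$ that does not return to $\Sigma$. The other points are \emph{blocked}, and they form a closed set.

The horizontal and vertical rays of $X_\tau$ cut these cones into finitely many closed \emph{quadrants}, which we label independently of $\tau$. For a quadrant $j$, let $w_j(\tau)$ be the supremum of the side lengths of free squares in $j$ with a corner at the apex. For instance, if $j$ is $\{x\ge0,\ y\ge mx\}$, then $w_j$ is the minimum of $\max(e^{-t}x,\ y-mx)$ over the blocked points of $j$. Put
\[
a_j(m,t)=-\log w_j(m+ie^{-t}).
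\]
Then $a_j(\cdot,0)$ is bounded on $I$, and $0\le\partial_ta_j\le1$.

We will show that $X_\tau$ can degenerate only if two adjacent quadrants have very different sizes. In that situation the small quadrant rarely shrinks, while the large one often does.

\subsection{Limits of Delaunay triangulations}

Consider a sequence $\tau_n=m_n+ie^{-t_n}$ with $m_n\in B$ and $t_n\to\infty$, and write $X_n=X_{\tau_n}$. The slope $\mu$ on $X_n$ is the slope $m_n+e^{-t_n}\mu$ on $X$. Call the sequence \emph{admissible} if the density of $e^{t_n}(B-m_n)$ in every bounded interval tends to $1$, and the conformal moduli of the cylinders of $X_n$ are bounded. In this subsection the sequence is admissible, and we pass to subsequences freely.

We may assume that the Delaunay triangulations of the $X_n$ have the same combinatorics, that the directions of all edges converge, and that the vertices of each triangle converge when its circumradius is scaled to $1$. A triangle is \emph{fat} if it has three distinct limit vertices, and a \emph{needle} if it has two. A side of a triangle is \emph{long} if its endpoints have distinct limits, and \emph{short} otherwise. Intervals of slopes will always avoid the limit directions of the edges.

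Starting from a side of a fat triangle, cross needles from one long side to the other for as long as possible. We arrive either at a side of a fat triangle or at a short side of some triangle. Glue the limits of the fat triangles in the first case, and leave a boundary edge in the second. The components of the resulting surface are the \emph{pieces}.

We will use the following consequence of (F1). Suppose that, after rescaling, a connected open planar region is exhausted by regions immersed in $X_n\setminus\Sigma$. If these immersions converge near one point to an immersion into a closed piece, then they do so everywhere, and the limit avoids the vertices.

\begin{lemma}\label{L:pieces}
There is no closed chain of needles glued along long sides. A closed piece has no affine cylinder.
\end{lemma}

\begin{proof}
The holonomy of such a chain moves the points of an immersed circumdisc of radius $R$ by $o(R)$. This gives cylinders whose moduli tend to infinity.

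An affine cylinder in a closed piece has angle less than $\pi$, and it is a limit of cylinders of $X_n$. Both its slope interval and the complement of that interval have interior. This contradicts \eqref{E:B} and admissibility.
\end{proof}

\begin{lemma}\label{L:pencil}
Consider a pencil in $X_n$ at a point of $\Sigma$, with a fixed interval of slopes. There is a fixed subinterval for which one of the following holds for large $n$.
\begin{enumerate}[label=(\alph*)]
\item The subpencil is free up to a distance $s_n$, at which it meets a closed piece whose triangles have size comparable to $s_n$.
\item All trajectories of the subpencil spiral to hyperbolic cycles. In particular, the whole subpencil is free.
\end{enumerate}
\end{lemma}

\begin{proof}
Develop the pencil with its apex at $0$. We say that a \emph{jump} occurs when its free part meets, at distance $\rho$, a triangle $\Delta$ of circumradius $R\gg\rho$. For example, the first triangle gives a jump with $\rho=0$.

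At a jump, $0$ lies outside the open circumdisc of $\Delta$, since that disc immerses in $X_n\setminus\Sigma$. At scale $R$, therefore, $0$ converges to a limit vertex of $\Delta$. A subpencil enters the disc transversally and is free up to distance $2cR$, for some fixed $c>0$.

Take the point at distance $cR$ on the middle ray of this subpencil, and consider the triangle that contains it. The vertices of this triangle are at distance at least a constant times $R$ from the point. So either we have another jump, or the triangle is fat or a needle, of size comparable to $R$. By Lemma~\ref{L:pieces}, a chain of needles leads to a jump or to a piece.

If we reach a closed piece, (a) holds. If we reach a piece with boundary, Lemma~\ref{L:sep} gives a ray that in the limit spirals to a hyperbolic cycle or crosses the boundary. Both behaviors persist for nearby slopes and large $n$. The first gives (b). The second leads through a short side, and so gives a jump.

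If this process continues long enough, two jumps occur at the same limit vertex of the same triangle. The two developed circumdiscs have radii $R\ll R'$, and they are related by a holonomy map $\phi$ of ratio $R'/R$. The fixed point of $\phi$ is at distance $o(R)$ from $0$. Hence the free subpencil contains a fundamental domain for the action of $\phi$ on a slightly narrower sector. The quotient of that sector is part of an affine cylinder, and the corresponding rays spiral to its cycles. This gives (b).
\end{proof}

\begin{lemma}\label{L:small}
Let $j,j'$ be adjacent quadrants with $(a_{j'}-a_j)(m_n,t_n)\to+\infty$, and suppose that $a_{j'}(m_n,\cdot)$ is not constant on $[t_n,t_n+1]$. Then there are an interval $J$ and a number $k$ with the following property. For every $R$, all large $n$, and all $m\in m_n+e^{-t_n}J$, the function $a_{j'}(m,\cdot)$ is nonconstant on $[t_n,t_n+3]$ and constant on $[t_n+k,t_n+R]$.
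\end{lemma}

\begin{proof}
Use the coordinates of $X_n$. By symmetry we may take $j'=\{x\ge0,\ y\ge0\}$. Write $w(\mu,u)$ for the value of $w_{j'}$ at slope $\mu$ and time $t_n+u$, and put $w=w(0,0)$.

By hypothesis there is a blocked point with $w\le x<ew$ and $0\le y<w$. Let $\mu_0\in[0,1]$ be the limit of its slope, and take $J$ with closure in $(\mu_0-e^{-3},\mu_0)$. For $\mu\in J$, let $b\le\infty$ be the least abscissa of a blocked point with slope in $[\mu,0]$. Then
\[
\min(w/2,b)\le w(\mu,0)\le ew,\qquad w(\mu,3)\le e^{-3}\min(ew,b).
\]
This proves the first assertion.

Now apply Lemma~\ref{L:pencil} to the pencil with slopes in $J$, and replace $J$ by the middle third of the resulting subinterval. In case (b) put $s_n=\infty$. We claim that $w(\mu,0)/s_n\to0$ uniformly on $J$.

If not, we are in case (a), and $w(\mu_n,0)\ge cs_n$ for some $\mu_n\in J$. Then $w\ge cs_n/e$, and so $w_j(\tau_n)\gg s_n$. The quadrants $j$ and $j'$ for slope $0$, together with the quadrant $j'$ for slope $\mu_n$, form a sector. This sector is free up to a radius comparable to $s_n$, and it overlaps the subpencil. In the limit we obtain an infinite quadrant immersed in a closed piece and avoiding its vertices. This contradicts (F2) and Lemma~\ref{L:pieces}, and proves the claim.

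The function $w(\mu,\cdot)$ can decrease at time $u$ only if there is a blocked point with slope within $e^{-u}$ of $\mu$ and abscissa at most $e^uw(\mu,0)$. If $e^{-k}<|J|$ and $k\le u\le R$, such a point would lie in the free part of the subpencil for large $n$.
\end{proof}

\begin{lemma}\label{L:large}
Suppose that $X_n$ leaves every $\cK_k$. Then there are adjacent quadrants $j,j'$, an interval $J$, and a number $k$ such that, uniformly for $m\in m_n+e^{-t_n}J$ and large $n$,
\[
(a_{j'}-a_j)(m,t_n)\to+\infty,\qquad a_j(m,t_n+k)\ge a_j(m,t_n)+1.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:pencil} to each separatrix in turn. If (b) always held, a fixed interval of slopes on $X_n$ would be Morse--Smale, contrary to admissibility. So there is a closed piece $Y$. If no needle were used in gluing $Y$, then $Y$ would account for all the triangles, and $X_n$ would stay in some $\cK_k$. Hence some vertex $q$ of $Y$ is the limit of a closed chain of short sides. Let $s_n$ be the size of the triangles around $q$.

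We first find a free half-disc at a vertex of this chain. Fix a generic slope $\mu$. Develop the triangles around $q$ so as to sweep out the directions of the half-plane $y>\mu x$, and stop on each side at the first long edge that points out of it. Among the developed vertices that converge to $q$, let $p$ maximize $y-\mu x$. The half-disc of radius $cs_n$ above $p$ misses the boundary of the developed fan, and a long edge from $p$ enters it. It is therefore free. The same $p$ works for all $\mu$ in a small interval $J$.

Turn counterclockwise around $p$ from this half-disc, until we reach the first ray that is blocked within distance $c_0s_n$. Here $c_0$ is a small constant. Such a ray exists because $p$ is an endpoint of a short side. The sector swept out converges to a sector of $Y$ at $q$, where there are no other vertices within distance $2c_0$. So the ray is in fact blocked at distance $o(s_n)$.

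Shrink $J$ to avoid the limit slope of this ray. Let $j'$ be the first quadrant that contains the ray, and let $j$ be the preceding one. Then $w_{j'}=o(s_n)$, while $w_j$ is at least a constant times $s_n$.

By (F2), the pencil in $Y$ along the non-vertical side of $j$ contains a saddle connection with slope $\mu_0\in J$. For $\mu$ within $e^{-k}$ of $\mu_0$ on the appropriate side, its endpoint lies in $j$. It bounds $w_j$ at time $t_n+k$ by $Ce^{-k}s_n$. Take $k$ large and shrink $J$ accordingly.
\end{proof}

\subsection{Averaging}

For $E\subset B\times\R_+$ let
\[
d(E)=\limsup_{T\to\infty}\frac1T\,\big|E\cap\{t\le T\}\big|.
\]
Let $E^{(k)}$ be the set of $(m,t)\in B\times\R_+$ for which the set
\[
\{m' : |m'-m|\le ke^{-t},\ (m',t)\in E\}
\]
has measure at least $e^{-t}/k$. By Fubini's theorem, $d(E^{(k)})\le2k^2d(E)$.

Let $N_k$ be the set of $(m,t)$ for which either $t<k$ or the density of $B$ in $[m-ke^{-t},m+ke^{-t}]$ is less than $1-k^{-2}$. By the Lebesgue density theorem, $d(N_k)=0$.

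Let $C_M$ be the set where $X_\tau$ has a cylinder of modulus greater than $M$. We claim that $d(C_M)\to0$ as $M\to\infty$. Finitely many cylinders have a closed slope interval that contains $B$ or $\infty$, and their moduli stay bounded. For any other cylinder, the modulus is the Poisson integral of a measure on its closed slope interval, whose interior misses $B$. Fix $t$. If the modulus exceeds $M$ when $m$ is at distance $b$ from that interval, then it exceeds $M_0$ at all distances up to $b\sqrt{M/M_0}$. When $t$ is large these distances are less than $1$, because moduli are bounded at $t=0$. For a suitable constant $M_0$, the collar lemma bounds the number of cylinders of modulus greater than $M_0$ on any one surface. Summing over cylinders gives $d(C_M)=O(M^{-1/2})$.

\begin{proof}[Proof of Theorem~\ref{T:rec}]
For adjacent quadrants put $D=a_{j'}-a_j$, and let
\[
A_\Lambda=\{D>\Lambda,\ \partial_ta_{j'}>0\}.
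\]
We first show that $d(A_\Lambda)\to0$ as $\Lambda\to\infty$. Given $\varepsilon>0$, choose $M$ with $d(C_M)<\varepsilon$. For $k\ge3$, let $E_k$ be the set where $a_{j'}(m,\cdot)$ is nonconstant on $[t,t+3]$ and constant on $[t+k,t+R_k]$. Two times in the same fiber of $E_k$ cannot differ by a number in $[k,R_k-3]$. So we can choose $R_k$ with $d(E_k^{(k)})<2^{-k}\varepsilon$. For some integer $\Lambda$,
\[
A_\Lambda\subset N_\Lambda\cup C_M\cup\bigcup_{k\le\Lambda}E_k^{(k)},
\]
since otherwise we would obtain an admissible sequence contradicting Lemma~\ref{L:small}. Thus $d(A_\Lambda)<2\varepsilon$.

Integrating the derivative of $\max(D-\Lambda,0)$ gives
\[
\int_0^T\mathbf 1_{D>\Lambda}\,\partial_ta_j\,dt\ \le\ \int_0^T\mathbf 1_{D>\Lambda}\,\partial_ta_{j'}\,dt+O(1).
\]
Let $F_k$ be the set where, for some adjacent pair, $D>\Lambda_k$ throughout $[t,t+k]$ and $a_j$ increases by at least $1$ on that interval. By the last inequality and the preceding paragraph, we can choose $\Lambda_k$ with $d(F_k^{(k)})<2^{-k}\varepsilon$. The same compactness argument, now using Lemma~\ref{L:large}, gives a $\Lambda$ such that
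\[
\{(m,t):X_\tau\notin\cK_\Lambda\}\subset N_\Lambda\cup C_M\cup\bigcup_{k\le\Lambda}F_k^{(k)}.
\]
The distributions of $X_\tau$, for $(m,t)$ uniform in $B\times[0,T]$, are therefore tight as $T\to\infty$. Let $\nu$ be a limit of them. It is invariant under the Teichm\"uller flow by construction, and under the horocycle flow by the Lebesgue density theorem.

It remains to exclude translation surfaces. Choose a real symplectic basis of homology in which the first $B$-period of $\omega$ is $1$ and all other periods vanish. Let $\Omega(\tau)$ be the period matrix of $X_\tau$. The Hodge norm of $\omega$ satisfies
\begin{equation}\label{E:norm}
\|\omega\|_\tau^{-2}=\min\{v^T\im\Omega(\tau)\,v\ :\ v\in\R^g,\ v_1=1\}.
\end{equation}
This is at most the positive harmonic function $\im\Omega_{11}$. By Fatou's theorem, $\|\omega\|_\tau$ is bounded below for $t\ge0$ on almost every vertical line. Hence $\omega\ne0$ for $\nu$-almost every surface.
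\end{proof}

\section{Periods and Lyapunov exponents}\label{S:an}

From here on we suppose that Theorem~\ref{T:main2} is false. We fix an ergodic $P$-invariant probability measure $\nu$ on $\cM$ for which $\omega\ne0$ almost surely. By the Mautner phenomenon, $\nu$ is ergodic for the Teichm\"uller flow. The letter $Y$ denotes a $\nu$-typical surface.

\subsection{A holomorphic form with constant periods}

Let $\eta$ be the holomorphic $1$-form on $Y_\tau$ whose real part represents $\omega$.

\begin{lemma}\label{L:eta}
The surface $Y$ has no affine cylinder, and the class $[\eta]\in H^1(Y;\C)$ does not depend on $\tau$.
\end{lemma}

\begin{proof}
If affine cylinders occurred with positive probability, then by horocycle invariance so would horizontal hyperbolic cycles. The largest angle of a cylinder containing such a cycle is less than $\pi$, and it tends to $\pi$ under the Teichm\"uller flow. This contradicts Poincar\'e recurrence.

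Let $f=\|\omega\|^{-2}$. By \eqref{E:norm}, $f$ is superharmonic on each disc, so
\[
\Delta\log f\le-|\nabla\log f|^2
\]
in the hyperbolic metric. Now $\Delta=U^2+A^2+A$, where $U$ and $A$ generate the horocycle and Teichm\"uller flows. The first two derivatives of $\log f$ are bounded, by the Cauchy estimates for holomorphic maps into Siegel space. A bounded derivative of a measurable function along a probability-preserving flow has mean zero. Hence $\int\Delta\log f\,d\nu=0$, and $f$ is constant on almost every disc.

Let $v$ attain the minimum in \eqref{E:norm} at one point. The harmonic function $v^T\im\Omega\,v$ attains its minimum there, so it is constant, and $v$ is the minimizer everywhere. Thus $\im\Omega\,v=(f,0,\dots,0)^T$ is constant, and so is $\Omega v$. These are the periods of a fixed multiple of $\eta$.
\end{proof}

\begin{lemma}\label{L:Bloch}
Consider a holomorphic family of pointed Riemann surfaces $(X,p_1)$ of genus $g$, with holomorphic $1$-forms $\psi$ whose periods are constant. Put $F_\psi=\int_{p_1}\psi$.
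\begin{enumerate}
\item Along the deformation given by a Beltrami differential $\mu$,
\[
|\dot F_\psi|\le C_g\,\|\mu\|_\infty\|\psi\|\sqrt{1+M},
\]
where $M$ is the largest modulus of a nonseparating annulus in $X$.
\item On the disc of $Y$, the function $\tau\mapsto F_\eta(q)$ is Lipschitz for the hyperbolic metric, uniformly in $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $\|\mu\|_\infty=\|\psi\|=1$. The function $\dot F_\psi$ is single-valued and satisfies $\bar\partial\dot F_\psi=\mu\psi$. So $2\pi|\dot F_\psi(q)|=|\int\mu\psi\wedge\varpi|$, where $\varpi$ is any meromorphic form whose only poles are simple ones at $q$ and $p_1$, with residues $\pm1$.

By compactness of the Deligne--Mumford space, it is enough to bound this integral near a given stable pointed curve. There we take $\varpi$ to be a local section of the dualizing sheaf with the required poles. The complement of the collars around the nodes contributes $O(1)$. On a collar with coordinate $u\in\C/2\pi i\Z$ we have
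\[
\psi=(a+O(e^{-d}))\,du,\qquad\varpi=(b+O(e^{-d}))\,du,
\]
where $d$ is the distance to the ends. Here $b$ is bounded, and so is $|a|^2$ times the modulus. The collar contributes a constant times $ab\int\mu$, up to $O(1)$. Since $a=0$ for a separating collar, (i) follows.

For (ii), include all of $\Sigma$ among the marked points. Now $\mu$ is a constant multiple of $\overline{dz}/dz$, where $z=z_\tau$. We first show that $d\log(dz/du)$ is bounded on the collars. Let $\sigma$ be a local section of the dualizing sheaf, with auxiliary simple poles, that has nonzero residue at every node. Then $v=\log|e^{-F_\eta}dz/\sigma|$ is a single-valued harmonic function whose logarithmic singularities have bounded total strength. So its energy on each set $\{c<v<c+1\}$ is bounded. By Bloch's theorem, $\nabla v$ is bounded on the collars. Since $\eta/du$ is bounded, so is $d\log(dz/du)$.

It follows that $dz=c\,e^{\kappa u+O(e^{-d})}du$ with $\kappa$ bounded. Moreover $\re\kappa\in\Z$, because the holonomy is positive. If $\re\kappa\ne0$, the mean of $\mu$ over each circle is $O(e^{-d})$, so $\int\mu=O(1)$. If $\re\kappa=0$ and the collar is long, its core is homotopic to a cycle. By Lemma~\ref{L:eta} this cycle lies in a Euclidean cylinder. The modulus of that cylinder is unbounded on the disc, while the norm and periods of $\eta$ are constant. Hence $a=0$.
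\end{proof}

\subsection{The extreme exponents}\label{SS:exp}

Let $V=H^1(Y,\Sigma;L)$, and let $\bx,\by\in V$ be the classes of $dx,dy$. Let $V_{\rm rel}$ be the kernel of $V\to H^1(Y;L)$. For a real class $c\in V$, define
\[
\|c\|_t=\inf\ \sup_Y\sqrt{f^2+e^{2t}g^2},
\]
where the infimum is over smooth representatives $f\,dy+g\,dx$ with compact support in $Y\setminus\Sigma$. This is the norm $\|\cdot\|_0$ of the surface $Y_{ie^{-t}}$. It is nondecreasing in $t$, while $e^{-t}\|c\|_t$ is nonincreasing. So the Oseledets theorem applies, with exponents in $[0,1]$. The classes $\by$ and $\bx$ have exponents $0$ and $1$.

Let $\ell_i(\tau)$ be the length on $Y_\tau$ of the shortest saddle connection from $p_i$, measured in a fixed cone chart.

\begin{lemma}\label{L:exp}\hfill
\begin{enumerate}
\item There are $\delta_i\in(0,1)$ such that $t^{-1}\log\ell_i(ie^{-t})\to-\delta_i$. The exponents of $V_{\rm rel}$ are among the $\delta_i$.
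\item The exponents $0$ and $1$ of $V$ are simple.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The limit exists by the ergodic theorem, and $\delta_i\in[0,1]$. If $\delta_i=0$, then $\ell_i$ is constant on almost every vertical line in $\HH$, hence on every one. This fails above the slope of a non-vertical saddle connection from $p_i$. If $\delta_i=1$, the shortest saddle connection is horizontal. But by horocycle invariance $Y$ has no horizontal saddle connection.

The space $V_{\rm rel}$ is spanned by one class for each $p_i$. The norm of that class times $\ell_i$ is a function on $\cM$, which gives the statement about exponents. We note also that $Y$ has no vertical saddle connection, since the ratio of its length to $\ell_i$ would tend to infinity.

(ii) We first show that with positive probability
\begin{equation}\label{E:fill}
\text{every infinite horizontal half-trajectory meets every infinite vertical one.}
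\end{equation}
By (F4), there are finitely many vertical segments such that each infinite vertical half-trajectory accumulates on one of them. Cut $Y$ along each of these segments in turn and apply Lemma~\ref{L:sep}. For an open set of slopes $m$, every infinite half-trajectory of slope $m$ then crosses all of the segments. Horocycle invariance gives \eqref{E:fill} with positive probability. By ergodicity it is enough to prove simplicity for such $Y$.

On the Oseledets space of exponent $0$, the volume of the unit ball is monotone in $t$ and has zero mean rate of change. It is therefore constant, and so is the norm. Let $c$ lie in this space, with $\|c\|_t=1$ for all $t$. Choose representatives $f_n\,dy+g_n\,dx$ with $\sup|f_n|\to1$ and $\sup|g_n|\to0$. Along a subsequence their local primitives converge uniformly. So $c$ is represented by $f\,dy$, where $|f|\le1$ and $f$ is constant along horizontal trajectories. Moreover $f_n\to f$ weakly on every vertical segment.

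By the Hahn--Banach theorem there is a closed $L^*$-valued $1$-current $S$ on $Y\setminus\Sigma$, of mass $1$ for $t=0$, with $S(c)=1$. Evaluating $S$ on the representatives above shows that $S$ is vertical. So it is an integral of vertical trajectories against a signed transverse measure. On almost every one of these trajectories, $f$ is equal almost everywhere to the sign of that measure. By \eqref{E:fill}, $f$ is constant, and $c=\pm\by$.

The proof for the exponent $1$ is the same, with $x$ and $y$ exchanged and time reversed.
\end{proof}

\subsection{Subharmonic functions}

We will use the following lemma twice.

\begin{lemma}\label{L:sub}
Let $\varphi_Y$ be a measurable family of subharmonic functions on $\HH$ such that $\varphi_Y(m+ie^{-t})\le C_Y(1+t)$ for $|m|\le1$ and $t\ge0$. Suppose that, for some $\delta>0$, the measure of
\[
\{(Y,m):|m|\le1,\ \varphi_Y(m+ie^{-t})>-\delta t\}
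\]
tends to $0$. Then $\varphi_Y\equiv-\infty$ almost surely.
\end{lemma}

\begin{proof}
Along a sequence of times, for almost every $Y$, the exceptional set of $m$ has measure $o(1)$. Bound $\varphi_Y$ at a fixed interior point by harmonic measure on the boundary of $[-1,1]\times[e^{-t},1]$. The top and the two sides contribute at most a constant. On the bottom, harmonic measure has bounded density and mass bounded below. So the bottom contributes at most $-c\delta t+o(t)$.
\end{proof}

\section{The Zariski closure of a disc}\label{S:alg}

\subsection{An algebraic foliation}

Consider the algebraic variety of tuples $(X,\Sigma,\nabla,\eta,\Pi)$ of the following kind. The pair $(X,\Sigma)$ is a pointed curve with level $3$ structure, $\eta$ is a holomorphic $1$-form, and $\nabla$ is a holomorphic connection on $L=K_X^{-1}(\sum k_ip_i)$. We trivialize $L$ at $p_1$. Up to a scalar there is one $L$-valued $1$-form $\zeta$ with divisor $\sum k_ip_i$. Finally, $\Pi$ is a plane containing $[\zeta]$ in the space $V=H^1(X,\Sigma;L)$, which is now a complex vector space.

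Put $H=H^1(X;\C)$. The holonomy class $\omega\in H$ is defined modulo $2\pi iH^1(X;\Z)$. By the algebraicity of the Gauss--Manin connection, the differentials of $\omega$ and $[\eta]$ are algebraic. Likewise $V$ is an algebraic bundle with an algebraic flat connection along the level sets of $\omega$. On these level sets, the point $[\zeta]\in\mathbb PV$ is a local coordinate for $(X,\Sigma,\nabla)$; see \cite{Ve}.

The disc of $Y$ maps holomorphically to this variety, with $\zeta=dz_\tau$ and $\Pi=\langle\bx,\by\rangle$. By ergodicity, almost all discs have the same Zariski closure $Z$. A proper subvariety of $Z$ meets each of them in a discrete set, so it has $\nu$-measure zero. We may therefore replace $Z$ by a Zariski open subset whenever convenient.

Let $\cF$ be the algebraic foliation of $Z$ by the level sets of $(\omega,[\eta])$. By Lemma~\ref{L:eta}, each disc lies in a leaf. The discs are also integral curves of an algebraic line field, defined by requiring in addition that $\Pi$ be constant.

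\begin{lemma}\label{L:Lie}
Let $E$ be an algebraic bundle on $Z$ with a flat connection along an algebraic foliation to which the discs are tangent. Let $\hat Z$ be the Zariski closure, in the frame bundle, of a flat frame along one disc. After shrinking $Z$, the following hold.
\begin{enumerate}
\item $\hat Z\to Z$ is a principal bundle under an algebraic group $G$.
\item The values of the connection form on the tangent vectors to $\hat Z$ that lie over the foliation form a Lie algebra $\fg$ that does not depend on the point. It contains $\operatorname{Lie}G$ and is normalized by $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Picard--Vessiot theory over the differential field $\C(Z)$, which embeds in the field of meromorphic functions on the disc.

For (ii), let $\vartheta$ be the connection form. For vector fields $v,w$ on $\hat Z$ over the foliation, flatness gives
\[
v\,\vartheta(w)-w\,\vartheta(v)-\vartheta([v,w])+[\vartheta(v),\vartheta(w)]=0.
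\]
Taking $v\in\ker\vartheta$ shows that the image of $\vartheta$ is constant along the lifted disc. By Zariski density it is constant on $\hat Z$. The same identity then shows that it is closed under brackets. The last two statements follow from (i).
\end{proof}

In particular, $\fg$ defines an algebraic subbundle of $\operatorname{End}E$. A subspace invariant under both $\fg$ and $G$ defines an algebraic subbundle of $E$ that is flat along the foliation.

\subsection{The space of leaves}

Put $\chi=\omega-[\eta]$. This is the holonomy class of another algebraic connection on $L$. On the discs $\chi$ is imaginary, so there this connection is the unitary one.

Let $M$ be the Zariski closure of the monodromy group of $H$ over $Z$, with Lie algebra $\fm$. It is connected because of the level structure. By Deligne \cite{De}, it is semisimple and is normalized by the Hodge grading at each point.

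View $L$ as a section of the family of Jacobians, and split $H=H_0\oplus H_1\oplus H_2$ into rational subvariations as follows. The part $H_0$ consists of the monodromy invariants. The part $H_1$ corresponds to the smallest abelian subscheme that contains a multiple of the component of $L$ complementary to $H_0$. The component of $L$ in $H_2$ is then torsion. Subscripts on $\chi$ and $\eta$ will denote components. Andr\'e's theorem \cite[Theorem 3]{An} says that the Zariski closure of the affine monodromy group of $\chi_1$ contains all translations of $H_1$.

\begin{lemma}\label{L:trans}
On $Z$, the classes $\chi_0$ and $[\eta_0]$ are constant, and $\chi_2$ is a locally constant element of $2\pi iH^1(X;\Q)$. Locally, $(\chi_1,[\eta])$ is a submersion into $H_1\times M[\eta]$, and its fibers are the leaves of $\cF$.
\end{lemma}

\begin{proof}
The first statements are algebraic conditions that hold on a disc. For the last, apply Lemma~\ref{L:Lie} to the foliation with one leaf and to the flat bundle in which $(\chi_1,1,[\eta])$ is an algebraic section. This section is flat along the disc, so its coordinates are constant on $\hat Z$. The image of its derivative is therefore its image under $\fg$.

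The connection has regular singularities, so $\fg\subset\fm\ltimes H_1$. The analytic group with Lie algebra $\fg$ contains a finite-index subgroup of the monodromy group, so it is Zariski dense in $M\ltimes H_1$. A Lie algebra contains the derived algebra of its algebraic hull. Since $\fm\ltimes H_1$ is perfect, $\fg=\fm\ltimes H_1$.
\end{proof}

\subsection{The leaves are linear}

From now on, $\fg$ and $G$ are given by Lemma~\ref{L:Lie} for $V$ and $\cF$. At the point of $Z$ given by $Y$, let $W$ be the smallest $\fg$-invariant subspace of $V$ that contains $\bx$.

\begin{lemma}\label{L:W}
The spaces $W$ are fibers of an algebraic subbundle that is flat along $\cF$. The algebra $\fg$ contains a rank one operator $e$ with $e\by=\bx$ and $e\bx=0$. Moreover $W\subset\fg[\zeta]$.
\end{lemma}

\begin{proof}
The group $G$ preserves $\Pi$. A finite $G$-invariant subset of $\mathbb P\Pi$ gives a $P$-equivariant finite set of points $[\by-\sigma\bx]$ with $\sigma\in\C\cup\{\infty\}$. The only probability measure on $\C\cup\{\infty\}$ that is invariant under the real affine group is the point mass at $\infty$. So such a subset can only be $\{[\bx]\}$.

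An algebraic subgroup of $\mathrm{PGL}_2(\C)$ without nontrivial unipotent elements preserves a finite set of at least two points. Therefore the image of $G$ in $\mathrm{PGL}(\Pi)$ is either the whole group, or it fixes $[\bx]$ and contains the unipotent group fixing $[\bx]$. In both cases $W$ is generated under $\fg$ by a $G$-invariant subspace, namely $\Pi$ or $\C\bx$. This proves the first statement. In both cases, also, some element of $\fg$ sends $\by$ to $\bx$ modulo $\by$.

The subbundle $\fg\subset\operatorname{End}V$ is invariant under the Teichm\"uller flow, so it is the sum of its Oseledets components. By Lemma~\ref{L:exp}(ii), the component of exponent $1$ of the element just found is $e=\bx\otimes\by^*$. Here $\by^*$ takes the value $1$ on $\by$ and vanishes on the other Oseledets spaces.

For $g$ near the identity in the analytic group of $\fg$, we have $geg^{-1}[\zeta]=\by^*(g^{-1}[\zeta])\,g\bx$, with a nonzero coefficient. The vectors $g\bx$ span $W$, so $W\subset\fg[\zeta]$.
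\end{proof}

We still have to show that $\by\in W$. Give $L$ its harmonic metric, normalized at $p_1$, and give $H^1(X;L)$ the $L^2$ metric. Let $W'$ be the image of $W$ in $H^1(X;L)$.

\begin{lemma}\label{L:compl}
The orthogonal complement of $W'$ is flat along the discs.
\end{lemma}

\begin{proof}
By Simpson \cite{Si2}, the direct image of a harmonic bundle under a smooth projective family is harmonic for the $L^2$ metric. This applies to $H^1(X;L)$ on each leaf. Let $\varphi$ be the logarithm of the norm of a flat local section of $\det W'$. Then $\varphi$ is plurisubharmonic on the leaves, and where it is pluriharmonic the complement of $W'$ is flat.

On a disc, $\chi_1$ is imaginary. By Lemma~\ref{L:trans}, the leaf of the disc is locally a limit of leaves on which $\chi_1\in2\pi iH^1(X;\Q)$. So it is enough to prove pluriharmonicity on a component $Z'$ of a locus where $\chi_1$ is torsion of a given order. This is a smooth quasi-projective variety on which $\chi$ is imaginary. It is foliated by the fibers of the submersion $[\eta]$ into $M[\eta]$. Let $a$ and $b$ be the dimension and codimension of the leaves. We will apply Stokes' theorem on $Z'$.

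\emph{A transverse volume.} The closed form $\Theta=dd^c\|\eta\|^2$ is the pullback under $[\eta]$ of the Hermitian intersection form. The tangent space $\fm[\eta]$ is stable under the Hodge grading, so the intersection form is nondegenerate on it. Up to sign, $\Theta^b$ is therefore a positive transverse volume form.

\emph{A metric.} Compactify $Z'$ by a normal crossing divisor, in such a way that $[1:\eta]$ extends as a section of the projectivized sum of the trivial bundle and the extended Hodge bundle. Let $\rho\ge2$ be comparable to minus the logarithm of the distance to this divisor. Let $\kappa_0$ be a complete K\"ahler metric of Poincar\'e type on $Z'$. By the Schwarz lemma, a multiple of $\kappa_0$ dominates the Teichm\"uller and Siegel metrics. Since $\Theta=|(\nabla\eta)^{1,0}|^2-|(\nabla\eta)^{0,1}|^2$, for large $C$ the form
\[
\kappa=C\kappa_0+dd^c\log(1+\|\eta\|^2)
\]
satisfies $\kappa\ge\kappa_0$, and $\pm\Theta\le C_R\,\kappa$ on $\{\|\eta\|\le R\}$.

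Hodge norms of nonvanishing local sections of the extended bundle are bounded above and below by powers of $\rho$. So near the divisor, $\kappa$ has local potentials that are $O(\log\rho)$. Consider a region where the coordinates defining the divisor satisfy $T_i\le-\log|u_i|\le2T_i$. Apply the Chern--Levine--Nirenberg inequality in the coordinates $\log u_i/T_i$. It bounds the volume of this region by
\[
C\,(\log\max T_i)^{a+b}\Big/\prod T_i.
\]
Summing over dyadic $T_i$ shows that $\sqrt\rho$ is integrable for $\kappa$.

\emph{Integration by parts.} The form $d^c\varphi$ is globally defined along the leaves. The squared norm of a class is the infimum of $\int|\alpha|^2e^{-2\re F_\eta}$ over its representatives $\alpha$, and moduli of annuli in $X$ are $O(\rho)$. So Lemma~\ref{L:Bloch}(i) gives $|d^c\varphi|_\kappa\le C_R\sqrt\rho$ on $\{\|\eta\|\le R\}$.

Let $\beta\ge0$ be a smooth compactly supported function of $\|\eta\|$. It is constant on leaves. The form $\beta\,d^c\varphi\wedge\kappa^{a-1}\wedge\Theta^b$ is integrable, and its derivative $\beta\,dd^c\varphi\wedge\kappa^{a-1}\wedge\Theta^b$ has constant sign. Since $\kappa$ is complete, this derivative vanishes. Hence $dd^c\varphi=0$ along the leaves.
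\end{proof}

By the \emph{cone} over a leaf we mean the set of its points together with a choice of $\zeta$.

\begin{thm}\label{T:linear}
We have $\Pi\subset W$. On the cone over each leaf, the map $[\zeta]$ is locally a submersion into $W$. All Lyapunov exponents of $V/W$ are positive.
\end{thm}

\begin{proof}
By Lemma~\ref{L:exp}, the images of $\bx$ and $\by$ in $H^1(Y;L)$ are nonzero, and the image of $\by$ spans an Oseledets space. So that image lies either in $W'$ or in the invariant complement given by Lemma~\ref{L:compl}. By ergodicity the same alternative holds almost surely. In the second case the complement contains the image of $\by-m\bx$ for almost all $m$, hence the image of $\bx$. This is impossible, because $\bx\in W$.

Thus $\by\in W+V_{\rm rel}$. Since $0$ is not an exponent of $V_{\rm rel}$, we get $\by\in W$. As the exponent $0$ is simple, the exponents of $V/W$ are positive.

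In the frames of $\hat Z$, the class $[\zeta]$ takes values in a fixed plane. So the image of its covariant derivative along the cone is $\Pi+\fg[\zeta]$, which equals $W$ by Lemma~\ref{L:W}. These conclusions are algebraic, so they hold on $Z$.
\end{proof}

\subsection{Deforming the holonomy}

Let $\psi$ be an algebraic section of the Hodge bundle over $Z$ whose periods are constant along $\cF$. Work over $\C[\epsilon]$ with $\epsilon^2=0$, and let $V_\epsilon$ be the relative cohomology for the holonomy class $\omega+\epsilon[\psi]$. It is flat along $\cF$, and it has the section $[e^{\epsilon F_\psi}\zeta]$.

\begin{thm}\label{T:deform}
There is such a section $\psi\ne0$, and a free $\C[\epsilon]$-subbundle $W_\epsilon\subset V_\epsilon$ that is flat along $\cF$, reduces to $W$, and contains $[e^{\epsilon F_\psi}\zeta]$.
\end{thm}

\begin{proof}
We first construct $\psi$ and $W_\epsilon$ without the last condition. Locally, $W$ is a holomorphic function of $(\omega,[\eta])$. So we obtain $W_\epsilon$ by differentiating $W$ along any algebraic transverse vector field that is constant along the leaves and has $\dot\omega=[\psi]$.

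\emph{Case 1: $\eta_1\ne0$.} Take $\psi=\eta_1$, with $\dot\chi_1=[\psi]$ and $[\eta]$ fixed. This is allowed by Lemma~\ref{L:trans}.

\emph{Case 2: $\eta_1=0$ and $\eta_2\ne0$.} Let $h$ act by $1$ on $H^{1,0}$ and by $-1$ on $H^{0,1}$. Since $h$ normalizes the semisimple algebra $\fm$, it is the sum of some $h'\in\fm$ and an operator commuting with $\fm$. Decompose $H$ into irreducible complex subvariations. On a summand with Hodge numbers $(p,q)$, the operator $h'$ is the traceless part of $h$. So it multiplies the corresponding component of $\eta$ by the constant $2q/(p+q)$. Take $\psi=h'\eta$, with $[\dot\eta]=[\psi]$ and $\chi$ fixed.

If $\psi$ were zero, then $\eta$ would lie in summands with $q=0$, which have unitary monodromy. On a disc $\chi_2=-i\im[\eta_2]$. So the nonzero rational class $\chi_2/2\pi i$ would have a bounded, hence finite, monodromy orbit. It would then lie in $H_0$, which is absurd.

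\emph{Case 3: $\eta=\eta_0$.} Now $\cF$ has one leaf. The family of curves maps to a fixed abelian variety $A$ with $H^1(A;\C)=H_0$, sending $p_1$ to $0$, and $\xi_0=e^\omega$ is a character of $\pi_1(A)$. Every character $\xi$ gives a local system $V_\xi$ on $Z$. Let $\cA_\xi$ be the linear span of its monodromy group, and put
\[
S=\{\xi:\dim\cA_\xi\le\dim\cA_{\xi_0}\}.
\]
This is a closed subvariety defined over $\Q$. The Gauss--Manin connection on $V_\xi$ has regular singularities, so $\cA_\xi$ is also the span of its differential Galois group. Hence an automorphism of $\C$, acting on algebraic connections, carries $S$ to the set defined in the same way for the conjugate family. That is, $S$ is an absolute closed set.

By Simpson \cite{Si1} and Budur--Wang \cite{BW}, such a set is a finite union of torsion translates of subtori whose tangent spaces are rational Hodge substructures. The substructure belonging to a component through $\xi_0$ contains $\log|\xi_0|=\omega$, and hence $[\eta]$. So $\xi_c=e^{\omega+c[\eta]}$ lies in $S$ for all $c$. By semicontinuity, $\dim\cA_{\xi_c}$ is constant for small $c$.

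We have $\fg\subset\cA_{\xi_0}$, so some element of $\cA_{\xi_0}$ sends $\bx$ to $\by$. Its product with $e$ is a rank one idempotent $\pi$ whose image generates $W$. Extend $\pi$ to holomorphically varying idempotents $\pi_c\in\cA_{\xi_c}$. The dimensions of $\cA_{\xi_c}\pi_c$ and $\cA_{\xi_c}(1-\pi_c)$ are lower semicontinuous and have constant sum, so they are constant. The images of the $\pi_c$ therefore generate a holomorphic family of sub-local systems through $W$. Take $\psi=\eta$, and let $W_\epsilon$ be the first-order part of this family.

\emph{The last condition.} In each case, define a section $g$ of $V/W$, depending linearly on $\zeta$, by
\[
[e^{\epsilon F_\psi}\zeta]\equiv\epsilon g\pmod{W_\epsilon}.
\]
It is algebraic: by construction in Cases 1 and 2, and by regularity of the connection in Case 3.

On the disc of $Y$, with $\zeta=dz_\tau$, it is a holomorphic function $g(\tau)$ with values in a fixed vector space. Its coordinates are combinations of integrals of $dz_\tau$ and $F_\psi\,dz_\tau$ along fixed paths. Moduli on $Y_\tau$ are $O(e^t)$ for $|m|\le1$ and $t\ge0$. So Lemma~\ref{L:Bloch}(i) gives $\log|g(\tau)|\le C_Y(1+t)$ there.

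On the other hand, the norm of $g(\tau)$ computed on $Y_\tau$ is a measurable function of $Y_\tau$. Its distribution therefore does not depend on $\tau$. The exponents of $V/W$ are positive, so for some $\delta>0$ we have $\log|g(\tau)|\le-\delta t$ with probability tending to $1$. By Lemma~\ref{L:sub}, $g$ vanishes on the discs, and hence on $Z$.
\end{proof}

\section{Proofs of the main results}\label{S:end}

\subsection{A residue computation}

Let $\psi$ be given by Theorem~\ref{T:deform}. Put $F=F_\psi$ and $\phi=\zeta/\psi$, so that $\phi$ is a meromorphic section of $L$. After shrinking $Z$, the points $q$ of $\Sigma\cup\{\psi=0\}$ form disjoint local sections along which the orders of $\zeta$ and $\psi$ are constant. Write
\[
c_q=\operatorname{ord}_q\phi,\qquad s_q=F(q).
\]

\begin{lemma}\label{L:res}
For every vector $v$ tangent to a leaf, $\sum_qc_q\,|ds_q(v)|^2=0$.
\end{lemma}

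\begin{proof}
Work locally on the cone over the leaf. Lift a holomorphic vector field $v$ to the derivation $\partial_v$ that keeps $F$ fixed. This is well defined because the periods of $\psi$ are constant. A prime will denote differentiation with respect to $F$ along the curve.

Near $q$ choose a coordinate $u$ with $F=s_q+u^n$. Then $\partial_v=D_v-ds_q(v)\,\partial_F$, where $D_v$ is differentiation at fixed $u$. Consequently
\begin{equation}\label{E:res}
\operatorname{Res}_q\frac{\phi'}{\phi}\,dF=c_q,\qquad
\operatorname{Res}_q\frac{\partial_v\phi}{\phi}\,dF=-c_q\,ds_q(v).
\end{equation}

Fix a point of the cone. Let $\mathcal R$ be the space of functions on $\{q:c_q\ne0\}$ spanned by the constants and the functions $q\mapsto ds_q(v)$. By \eqref{E:res} and the residue theorem, $\sum c_qf(q)=0$ for every $f\in\mathcal R$. We will show that $\mathcal R$ is closed under multiplication. A unital algebra of functions on a finite set is closed under conjugation, so the lemma will follow.

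Let $v$ and $w$ be holomorphic vector fields. By Theorems~\ref{T:linear} and~\ref{T:deform}, the first derivatives of $[e^{\epsilon F}\zeta]$ span $W_\epsilon$. So there are vector fields $\Gamma_0,\Gamma_1$ such that the operator
\[
\mathsf D=\partial_v\partial_w-\partial_{\Gamma_0}-\epsilon\,\partial_{\Gamma_1}
\]
kills all relative periods of $e^{\epsilon F}\zeta$.

Let $\Phi=\int_{p_1}e^{\epsilon F}\zeta$. Then $\mathsf D$ kills the translation parts of the monodromy of $\Phi$, so
\[
h_0+\epsilon h_1=e^{-\epsilon F}\,\mathsf D\Phi
\]
defines two meromorphic sections $h_0,h_1$ of $L$. They are holomorphic away from the points $q$. Differentiating with respect to $F$ and taking the coefficient of $\epsilon$ gives
\begin{equation}\label{E:h}
-\partial_{\Gamma_1}\phi=h_1'+h_0.
\end{equation}

Near $q$ we claim that
\[
\mathsf D\Phi=ds_q(v)\,ds_q(w)\,\Phi''+(\text{a holomorphic multiple of }\Phi').
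\]
Indeed, $\Phi'=e^{\epsilon F}\phi$ is $u^{c_q}$ times a unit, so the terms with one factor $\partial_F$ are holomorphic multiples of $\Phi'$. The terms with no factor $\partial_F$ add up to a holomorphic function. If $q\notin\Sigma$, this is enough, because $c_q\le0$. If $q=p_i$, that function vanishes to order $k_i+1\ge c_q$, because $\mathsf D$ kills the period $\Phi(p_i)$.

Since $\Phi''=e^{\epsilon F}(\phi'+\epsilon\phi)$, it follows that $h_1/\phi$ is holomorphic everywhere, and so equals a constant $b$. It also follows that $h_0/\phi-ds_q(v)\,ds_q(w)\,\phi'/\phi$ is holomorphic at $q$. Multiply \eqref{E:h} by $dF/\phi$ and take the residue at $q$. By \eqref{E:res},
\[
c_q\,ds_q(\Gamma_1)=c_q\big(b+ds_q(v)\,ds_q(w)\big).
\]
Thus $\mathcal R$ is closed under multiplication.
\end{proof}

\subsection{Invariant measures}

\begin{proof}[Proof of Theorem~\ref{T:main2}]
The norm $\|\psi\|$ is constant on discs, hence almost surely constant, and we scale it to $1$. On the disc of $Y$, the form $\theta=e^{-F_\eta}dz_\tau$ has unitary holonomy. So we can define
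\[
\varphi_Y(\tau)=\int_{Y_\tau}\log\left|\frac{\theta}{\psi}\right|\,|\psi|^2.
\]

On the total space of the family, $\log|\theta/\psi|$ is pluriharmonic away from the divisor $\sum c_q[q]$. Also $|\psi|^2$ is the restriction to the fibers of the closed form $\frac i2\,dF\wedge d\bar F$. By the Poincar\'e--Lelong formula, $dd^c\varphi_Y$ is a constant multiple of $\sum c_q|ds_q|^2$. By Lemma~\ref{L:res}, $\varphi_Y$ is harmonic.

By Jensen's inequality and Lemma~\ref{L:Bloch}(ii), for $|m|\le1$ and $t\ge0$,
\[
2\varphi_Y(\tau)\le\log\int|\theta|^2=\log\int e^{-t-2\re F_\eta}\,dx\,dy\le C_Y(1+t).
\]

Changing the unit of length at $p_1$ adds the same constant to $\varphi_Y$ and to $\log\ell_1$. So $\varphi_Y(\tau)-\log\ell_1(\tau)$ is a measurable function of $Y_\tau$, and its distribution does not depend on $\tau$. By Lemma~\ref{L:exp}(i), $\varphi_Y(\tau)\le-\delta_1t/2$ with probability tending to $1$. Lemma~\ref{L:sub} now gives $\varphi_Y\equiv-\infty$, which is false. So the measure $\nu$ of \S\ref{S:an} does not exist.
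\end{proof}

\subsection{Morse--Smale directions}

\begin{proof}[Proof of Theorem~\ref{T:main1}]
If $\Sigma=\emptyset$, then $X$ is a torus foliated by hyperbolic cycles of all slopes, and every direction is Morse--Smale. Otherwise, openness was noted after Lemma~\ref{L:sep}. If the remaining slopes had positive measure, Theorem~\ref{T:rec} would give a measure that contradicts Theorem~\ref{T:main2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
Every Morse--Smale direction contains a hyperbolic cycle, which gives (i). If the Veech group of a triangulable surface were a lattice, its $\mathrm{SL}(2,\R)$-orbit in $\cM$ would carry an invariant probability measure. Theorem~\ref{T:main2} then gives (ii).
\end{proof}

\end{document}
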